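\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Equiangular tight frames of every rational redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\eps>0$, we show that if $N$ is divisible by a large enough power of two, then there is an equiangular tight frame of $N$ vectors in $\C^D$ for every integer $D$ between $\eps N$ and $(1-\eps)N$.
We also extend Tremain equiangular tight frames from triple systems to blocks of any size.
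As consequences, we disprove a divisibility conjecture of Fickus and obtain infinite families of strongly regular graphs.
\end{abstract}

\maketitle

\section{Introduction}

How far apart can $N$ lines through the origin of $\C^D$ be?
Welch~\cite{Welch} showed that unit vectors $\varphi_1,\ldots,\varphi_N$ spanning these lines satisfy
\begin{equation}
\label{eq.welch}
\max_{i\neq j}|\langle\varphi_i,\varphi_j\rangle|\geq\sqrt{\frac{N-D}{D(N-1)}}.
\end{equation}
The ensembles that attain this bound are the \textbf{equiangular tight frames} (ETFs)~\cite{SH}, and the basic problem is to decide for which $(D,N)$ they exist.

The known constructions produce thin families of parameters~\cite{tables}.
Steiner ETFs~\cite{FMT} come from block designs.
Fickus, Jasper, Mixon and Peterson~\cite{FJMP} used Steiner triple systems to construct \textbf{Tremain ETFs}, whose parameters are the case $K=3$ of
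\begin{equation}
\label{eq.negative}
D=\tfrac{S}{K}\big((K-1)S-1\big),\qquad N=(S-1)\big((K-1)S-1\big).
\end{equation}
Here $D$ is an integer precisely when $K$ divides $S(S+1)$.
Fickus and Jasper~\cite{FJ} went on to realize \eqref{eq.negative} for special values of $K$ and some congruence classes of $S$; for $K=4$, these are $S\equiv3\bmod8$ and $S\equiv7\bmod60$.
Further families come from tensor products~\cite{FM} and, when $N=2D$, from doubling and multiplication~\cite{FI,IJM,Gl}.
The only known obstructions to complex ETFs are Gerzon's bound and the recent Singer--Zauner gap~\cite{gap}, and these say nothing about large $N$ when $D/N$ stays away from $0$ and $1$.
Even so, ETFs have been expected to be rare.
Fickus conjectured that one of $D$, $N-D$ and $N-1$ must divide the product of the other two (see~\cite{JKM}).

This paper shows that complex ETFs are abundant.
Our main result, Theorem~\ref{thm.main}, gives an ETF for \emph{every} $D\in[\eps N,(1-\eps)N]$, provided that $N$ is divisible by a power of two that depends only on $\eps$.
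This is a positive proportion of all pairs $(D,N)$.
We do not know how to remove the condition on $N$ in general.
For the parameters \eqref{eq.negative}, a separate and much shorter construction needs no such condition, and it handles every $K$ and every large admissible $S$ (Corollary~\ref{cor.negative}).

Section~2 collects two tools.
Section~3 derives the main result from two propositions, which are proved in Sections~4 and~5.
Section~6 generalizes Tremain ETFs, and Section~7 records some consequences.

\section{Preliminaries}

An ETF of $N$ vectors in $\C^D$ exists precisely when there is an $N\times N$ orthogonal projection whose diagonal entries equal $\rho$ and whose other entries have modulus $\mu$, where
\[
\rho:=\frac DN,\qquad \mu^2:=\frac{\rho(1-\rho)}{N-1}.
\]
All of our projections are orthogonal.
An \textbf{edge} of a real symmetric matrix $\R$ is a pair $ij$ with $i\neq j$ and $R_{ij}\neq0$, and its \textbf{mass} is $R_{ij}^2$.
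If $\R$ is a projection, then the masses at $i$ sum to $R_{ii}(1-R_{ii})$.
For $f\colon\F_2^k\to\C$, put $\hat f(t):=2^{-k}\sum_gf(g)(-1)^{t\cdot g}$.
For $e\in\F_2$, the symbol $\ii^e$ means $1$ or $\ii$, so that $\ii^e\ii^{e'}=\pm\ii^{e+e'}$.
Different occurrences of $\pm$ in such formulas are unrelated.

\begin{lem}
\label{lem.paley}
Fix $c>1$.
If $V$ is large, then every multiple $X$ of $4$ in $[V^2/c,cV^2]$ is a sum of $V$ orders of real Hadamard matrices, each equal to $(1+o(1))X/V$.
\end{lem}

\begin{proof}
We use the orders $p+1$ with $p\equiv3\bmod4$ prime~\cite{Paley}.
Put $H=X/V$ and $h=H/\log H$.
By the Siegel--Walfisz theorem~\cite{Dav}, for $g\leq\log^2H$, each interval of length $h$ in $[H/2,2H]$ contains $(1+o(1))h/(\varphi(g)\log H)$ primes in each reduced class mod $g$.
So there are orders $H_1$ and $H_1+g$ of size $H+O(h)$ with $4\mid g$ and $g=O(\log H)$.
There is also an order $H_2=H+O(h)$ with $\gcd(H_2,g)=4$: take $p\equiv3$ modulo the $2$-part of $g$ and $p\equiv1$ modulo its odd part.

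Use $\lfloor V/2\rfloor$ copies of $H_1$ and fewer than $g$ copies of $H_2$, leaving a remainder divisible by $g$.
The other summands need to average $H+O(h)$.
Take them from two orders that are divisible by $g$ and lie within $O(h)$ on either side of this average, mixed so that the total falls short of $X$ by $O(h)$.
The shortfall is a multiple of $g$ and is $o(V)$, so we can remove it by changing some copies of $H_1$ to $H_1+g$.
\end{proof}

The next lemma is in the spirit of spectral tetris~\cite{tetris}, with added control of the small entries.

\begin{lem}
\label{lem.band}
For every $\eps>0$ there exist $b\geq2$ and $\kappa>0$ such that any sequence of at least $b$ numbers $p_i\in[\eps,1-\eps]$ with integer sum is the diagonal of a real projection in which every edge $ij$ satisfies $|i-j|\leq b$ and $|R_{ij}|\geq\kappa$.
\end{lem}

\begin{proof}
We first build a single block, starting with the scaling argument of Barthe and Forster~\cite{Barthe,Forster}.
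Let $q\in(0,1)^m$ have integer sum $r$ with $3\leq r\leq m-2$, and let $\mathbf A$ be a real $r\times m$ matrix whose maximal minors are all nonzero.
The function
\[
t\mapsto\log\det\big(\mathbf A\operatorname{diag}(e^t)\mathbf A^*\big)-q\cdot t=\log\sum_{|J|=r}\det(\mathbf A_J)^2e^{(1_J-q)\cdot t}
\]
attains its minimum, since $q$ is in the relative interior of the convex hull of the $1_J$.
At a minimizer, the projection onto the row space $W$ of $\mathbf A\operatorname{diag}(e^{t/2})$ has diagonal $q$.
Any $r$ coordinates of a vector in $W$ may be prescribed, and they determine it.

For $i\neq j$, the $(i,j)$ entry and the first $m-1$ diagonal entries have independent differentials at this point of the Grassmannian.
Otherwise $W$ is invariant under a non-scalar symmetric matrix $\mathbf Y$ whose only possible edge is $ij$.
Any $m-r+1$ indices other than $i,j$ support a unique line in $W$, which $\mathbf Y$ must preserve.
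Hence the diagonal of $\mathbf Y$ is a constant $y$ outside $\{i,j\}$.
The vectors of $(\mathbf Y-y\I)W\subseteq W$ are then supported in $\{i,j\}$, and so they vanish.
This forces $\mathbf Y=y\I$, a contradiction.

We may therefore perturb the projection, keeping its diagonal, so that its off-diagonal entries avoid any given finite list.
Moreover, nearby diagonals with the same sum are attained by nearby projections.
By compactness, if $m$ and the length of the list are bounded and $q\in[\eps/3,1-\eps/3]^m$, then the entries can be kept a fixed distance from the list.

Now put $k=\lceil10/\eps\rceil$ and $b=6k$, and cut the indices into intervals with lengths in $[2k,4k)$.
Pair each of the last $k$ indices $i$ of a non-final interval with $i'=i+k$.
Put $q_i=p_i+c_i$ and $q_{i'}=p_{i'}-c_i$, where $c_i$ is in the middle third of
\[
\big(\max\{0,p_{i'}-p_i\},\ \min\{1-p_i,p_{i'}\}\big),
\]
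and put $q_i=p_i$ at unpaired indices.
The displayed range has length at least $\eps$, so we can choose the $c_i$ from left to right to give $q$ an integer sum on every interval.
Take a direct sum of blocks with diagonal $q$, and rotate each pair of coordinates $i,i'$ to restore $p_i,p_{i'}$.
Each rotation has squared sine and cosine at least $\eps/3$, so the entry $ii'$ is bounded away from zero.
Every other off-diagonal entry is $0$, $ax$ or $ax+a'x'$, where $|a|,|a'|\in[\eps/3,1]$ and $x,x'$ are off-diagonal entries of consecutive blocks.
Choose the blocks from left to right, keeping their entries away from $0$ and from the boundedly many values $-ax/a'$.
\end{proof}

\section{ETFs of every dimension}

Our main result is the following.

\begin{thm}
\label{thm.main}
For every $\eps>0$ there is a power of two $N_0$ such that an equiangular tight frame of $N$ vectors in $\C^D$ exists whenever $N_0$ divides $N$ and $\eps N\leq D\leq(1-\eps)N$.
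\end{thm}

As with Steiner and Tremain ETFs, we divide the vectors into groups and use Hadamard matrices to spread out a sparse matrix.
In those constructions, each pair of groups is joined by one entry of the sparse matrix, and this forces divisibility conditions.
We allow many entries and prescribe only their total mass, which leaves a great deal of freedom.
We then spread these entries so that they overlap only in pairs that are a quarter turn out of phase.
(Real and imaginary matrices are combined in a similar way in~\cite{FI}.)

Let $\R$ be a real symmetric matrix whose indices, called \textbf{slots}, are partitioned into \textbf{groups} $\cS_v$.
A \textbf{$vw$-edge} $ij$ has $i\in\cS_v$ and $j\in\cS_w$, and $T_{vw}$ denotes the total mass of such edges.
We call $\R$ a \textbf{$C$-skeleton} if its edges can be partitioned into \textbf{classes} so that the following hold.
\begin{itemize}
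\item[(S1)] Each slot has at most $C$ neighbors, and these lie in distinct groups other than its own. Each edge has mass in $[1/C,1]$.
\item[(S2)] For $v\neq w$, there are between $1$ and $C$ $vw$-edges. They form a union of classes, each with total mass in $2^{-C}T_{vw}\mathbb Z$.
\item[(S3)] Each pair of groups $\{v,w\}$ has a set $Z=Z_{vw}$ of at most $C$ slots such that
\begin{itemize}
\item[(a)] both ends of every $vw$-edge lie in $Z$ and have no other neighbor in $Z$;
\item[(b)] in any class, $1_Z(i)-1_Z(j)$ is the same for all edges $ij$, where $i$ is always taken in the same group;
\item[(c)] no slot lies in more than $C$ of these sets.
\end{itemize}
\end{itemize}

\begin{prop}
\label{prop.skeleton}
For every $\eps>0$ there exist $\eta>0$, $T_0\geq100$ and $C$ such that the following holds for all large primes $V$.
Suppose the slots in groups $\{\cS_v\}_{v\in\F_V}$ carry numbers $p_i\in[\eps,1-\eps]$ with integer sum, all equal to one number $p$ apart from at most $\sqrt V$ \textbf{exceptional} slots in each group.
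Suppose $T\in[T_0,4T_0]$, and that numbers $T_{vw}=T_{wv}$ satisfy $|T_{vw}-T|\leq\eta T$ and
\begin{equation}
\label{eq.balance}
\sum_{i\in\cS_v}p_i(1-p_i)=\sum_{w\neq v}T_{vw}\qquad\forall v.
\end{equation}
Then there is a real projection that is a $C$-skeleton with diagonal $p_i$ and total masses $T_{vw}$, and in which no two exceptional slots of one group have neighbors in a common group.
\end{prop}

\begin{prop}
\label{prop.flatten}
For every $C$ there are arbitrarily large powers of four $M$ with the following property.
Let $\R$ be a $C$-skeleton and $\Xi$ an $\F_2$-vector space of size $2M$.
Give each slot $i$ a nonzero $d_i\in\Xi$ and a linear functional $e_i$ on $\Xi$.
Assume that for all $v\neq w$, some linear functional takes the value $e_i(d_i)$ at $d_i$ for every $i\in\cS_v$ with a neighbor in $\cS_w$.
Then there are vectors $u_i(\xi)\in\C^M$, $\xi\in\Xi$, such that
\begin{itemize}
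\item[(a)] for each $i$, we have $u_i(\xi+d_i)=u_i(\xi)$, and the resulting $M$ vectors are orthonormal;
\item[(b)] for all $v\neq w$, all $\xi,\xi'\in\Xi$ and every choice of signs,
\[
\bigg|\sum_{i\in\cS_v}\sum_{j\in\cS_w}\pm\,\ii^{e_i(\xi)+e_j(\xi')}R_{ij}\,u_i(\xi)^*u_j(\xi')\bigg|^2=\frac{T_{vw}}{M}.
\]
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Apply Proposition~\ref{prop.skeleton} with $\eps/2$, and take $M=Q^2$ from Proposition~\ref{prop.flatten}, large in terms of $\eps$, $T_0$ and $C$.
It suffices to treat all large $N$ divisible by $8M$.
By Bertrand's postulate, there is a prime $V$ for which $T:=\mu^2N^2/(MV^2)$ lies in $[T_0,4T_0]$.
Use Lemma~\ref{lem.paley} to write $N/(2M)=\sum_{v\in\F_V}H_v$, and put
\[
T_{vw}:=4M\mu^2H_vH_w=(1+o(1))T.
\]
Note that $3/Q\leq\mu H_v\leq2\sqrt{T_0}/Q$.
We build a projection $\mathbf P$ whose $v$th diagonal block acts on $\C^\Xi\otimes\C^{H_v}$.

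\emph{Step 1: The diagonal blocks.}
Let $\mathbf T_d$ denote translation by $d$ on $\C^\Xi$, and fix $d_\star\neq0$.
Identify the group of $M$ characters that are trivial on $d_\star$ with $\F_Q^2$.
Let $\mathcal D_v$ be the union of $\lfloor\rho Q\rfloor$ lines through the origin of $\F_Q^2$ (a partial spread~\cite{Dillon}), with the origin either kept or deleted.
Since $V\geq M$, we can arrange that $\sum_v|\mathcal D_v|\equiv D\bmod M$.
We have $\big||\mathcal D_v|-\rho M\big|\leq2Q$.
A nontrivial character of $\F_Q^2$ is trivial on exactly one line, so its sum over $\mathcal D_v$ has modulus at most $Q+1$.
Let $\mathbf\Pi_v$ be the projection onto the span of $\mathcal D_v$ in $\C^\Xi$, and put $p_v^\star:=2(\rho-\mu)-|\mathcal D_v|/M$.
Fourier inversion gives
\begin{equation}
\label{eq.rank}
\mathbf\Pi_v+\tfrac12p_v^\star(\I-\mathbf T_{d_\star})=(\rho-\mu)\I+\mu H_v\sum_{d\neq0}z_d\mathbf T_d
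\end{equation}
with real $z_d$ satisfying $\mu H_v|z_d|\leq3/Q$.
In particular, $|z_d|\leq1$.

For a linear functional $e$, let $\mathbf Y_{d,e}:=\mathbf\Delta^*\mathbf T_d\mathbf\Delta$, where $\mathbf\Delta=\operatorname{diag}(\ii^{e(\xi)})$.
For each $d\neq0$, fix $e_d$ with $e_d(d)=1$, so that the nonzero entries of $\mathbf Y_{d,e_d}$ are $\pm\ii$.
Take a real Hadamard matrix of order $H_v$ and single out $2M+1$ of its columns, $k_\star$ and $\{k_d\}_{d\in\Xi}$.
Call its other columns \textbf{ordinary}.
The matrix
\[
\mathbf P_v:=(\rho-\mu)\I+\mu\,\I\otimes k_0k_0^*+\mu\sum_{d\neq0}\Big(z_d\,\mathbf T_d\otimes k_\star k_\star^*+\sqrt{1-z_d^2}\,\mathbf Y_{d,e_d}\otimes k_dk_d^*\Big)
\]
has diagonal $\rho$, and its other entries have modulus $\mu$.

\emph{Step 2: The slots.}
Give each column $k$ a direction $d\neq0$ and a functional $e$.
The column $k_d$ with $d\neq0$ gets $(d,e_d)$, and $k_\star$ and $k_0$ get $(d_\star,0)$.
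Ordinary columns get $e=0$ and directions to be chosen below.
Let $\cS_v$ consist of the pairs $i=(k,\pm)$ other than $(k_\star,+)$.
Each slot inherits $d_i$ and $e_i$ from its column, and it has the rank-$M$ projection
\[
\mathbf E_i:=\tfrac12(\I\pm\mathbf Y_{d_i,e_i})\otimes kk^*/H_v,
\]
with the sign of the slot.
These projections are mutually orthogonal, and they are orthogonal to $\mathbf\Pi_v':=\mathbf\Pi_v\otimes k_\star k_\star^*/H_v$.
By \eqref{eq.rank},
\[
\mathbf P_v=\mathbf\Pi_v'+\sum_{i\in\cS_v}p_i\mathbf E_i,
\]
where $p_i=\rho-\mu$ for ordinary columns, whatever their directions.
The other $4M+1$ slots are exceptional and have $p_i=\rho+O(\sqrt{T_0}/Q)$.
Hence every $p_i$ lies in $[\eps/2,1-\eps/2]$.
Also, $M\sum_ip_i=D-\sum_v|\mathcal D_v|$, so the $p_i$ have integer sum.
With $h=2MH_v$, we have
\[
M\sum_{i\in\cS_v}p_i(1-p_i)=\operatorname{Tr}(\mathbf P_v-\mathbf P_v^2)=\mu^2h(N-h)=M\sum_{w\neq v}T_{vw},
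\]
which is \eqref{eq.balance}.
Let $\R$ be the projection given by Proposition~\ref{prop.skeleton}.

Say that two slots of a group conflict if they have neighbors in a common group.
Choose the directions of the ordinary columns one at a time, each outside the span of the directions already given to slots that conflict with its two slots.
There are at most $2C^2$ such slots, so this is possible.
Among the slots of $\cS_v$ with a neighbor in $\cS_w$, at most one is exceptional, and so distinct columns have linearly independent directions.
Thus Proposition~\ref{prop.flatten} applies.

\emph{Step 3: Assembly.}
For $i=(k,\pm)\in\cS_v$, let $\mathbf U_i$ be the $M\times2MH_v$ matrix whose column $(\xi,a)$ is
\[
(2H_v)^{-1/2}\,k(a)\,s_i(\xi)\,\ii^{e_i(\xi)}u_i(\xi).
\]
Here $s_i=1$ if the sign of $i$ is $+$, and otherwise $s_i$ is a character with $s_i(d_i)=-1$.
By (a), $\mathbf U_i\mathbf U_i^*=\I$ and $\mathbf U_i^*\mathbf U_i=\mathbf E_i$.
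Stack the $\mathbf U_i$, each padded with zeros outside its own block, into a matrix $\mathbf U$ with $N$ columns and orthonormal rows.
Then
\[
\mathbf P:=\mathbf U^*(\R\otimes\I_M)\mathbf U+\bigoplus_v\mathbf\Pi_v'
\]
is a projection.
Its diagonal blocks are the $\mathbf P_v$, since $\R$ has no edges inside a group.
By (b), each entry of its $(v,w)$ block has squared modulus $T_{vw}/(4MH_vH_w)=\mu^2$, as required.
\end{proof}

\section{Flattening a skeleton}

We first spread the edges between a single pair of groups.
As in Walker's alias method~\cite{Walker}, we distribute unequal masses over equal cells, with at most two masses in each cell.

\begin{lem}
\label{lem.alias}
Suppose at most $C$ numbers $w_l\in[1/C,1]$ have sum $T$ and are partitioned into classes with sums in $2^{-C}T\mathbb Z$.
If $k$ is large in terms of $C$, then there are unimodular functions $f_l$ on $\F_2^k$ such that
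\[
\sqrt{w_l}\,\hat f_l(t)=\ii^{t_k}\big(\pm x_l(t)\pm\ii y_l(t)\big),
\]
where $x_l(t),y_l(t)\geq0$ do not depend on the last bit $t_k$.
For each $t$, at most one $x_l(t)$ and at most one $y_l(t)$ is nonzero, their indices lie in a common class, and $\sum_l(x_l(t)^2+y_l(t)^2)=T/2^k$.
\end{lem}

\begin{proof}
Fix $a$ with $2^a\geq\max\{2^C,2C^2\}$, and let $k\geq2a+1$.
Tile $[0,2^a]$, one class after another, by intervals of length $2^aw_l/T\geq2$.
The classes then meet at integers.
Cut the $l$th interval into $2^{a_l}$ equal parts with length in $(\frac12,1]$, so that $1\leq a_l\leq a$.
Number all the cut points $0,1,2,\ldots$ from the left.
Each cell $[s,s+1)$ contains one or two of them.
Where there are two, discard the odd-numbered one.
The endpoints of the original intervals are even-numbered, so they survive.
We are left with points $c_s\in[s,s+1)$, ending with $c_{2^a}=2^a$.
Each piece $[c_s,c_{s+1}]$ is a fraction $2^{-a_l}$ or $2^{1-a_l}$ of some interval $l$.
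Define $\phi_s\in[0,\pi/2]$ by $\cos^2\phi_s=(s+1-c_s)/(c_{s+1}-c_s)$.

For each $l$, partition $\F_2^{k-a}$ into sets $E_s$, one for each piece of interval $l$, with densities equal to these fractions.
We may take $E_s$ to be a coset of a subspace that contains the last unit vector.
Write $E_s=g_0+\operatorname{span}\{b_1,\ldots,b_r\}$ for a basis that sums to this unit vector, and define
\[
\beta_s\Big(g_0+\sum_jn_jb_j\Big):=e^{-\pi\ii r/4}\prod_j\ii^{n_j}.
\]
Since $1-\ii=-\ii(1+\ii)$, we have
\[
\sum_{g\in E_s}\beta_s(g)(-1)^{t'\cdot g}=\pm|E_s|^{1/2}\,\ii^{t'_{k-a}}\qquad\forall t'\in\F_2^{k-a}.
\]
Index the characters of $\F_2^a$ as $\chi_s$ with $s$ taken mod $2^a$, and put
\[
f_l(g',g):=\beta_s(g)\big(\cos\phi_s\,\chi_s(g')+\ii\sin\phi_s\,\chi_{s+1}(g')\big)\qquad(g'\in\F_2^a,\ g\in E_s).
\]
This function is unimodular.
At a frequency $(\chi_s,t')$, only the cosine term of piece $s$ and the sine term of piece $s-1$ contribute.
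These give $x$ and $y$.
Their squares are $T/2^k$ times the lengths that the two pieces occupy in the cell $[s,s+1)$.
If $s=0$, or if the two pieces belong to different classes, then the second length is zero.
\end{proof}

It remains to carry out this spreading for all pairs of groups at once.
Condition (S3) ensures that the work done for one pair multiplies all edges in any other class by a common phase.
To expose these phases, we use functions of Maiorana--McFarland type~\cite{McF,Dillon}.

\begin{proof}[Proof of Proposition~\ref{prop.flatten}]
Color the pairs of groups with $n=n(C)$ colors so that the sets $Z_{vw}$ of any one color are disjoint and have no edges between them.
Give each edge the color of its pair.
By (S3a), the edges of one color form an induced matching.
Take $k\geq C$ even and large enough for Lemma~\ref{lem.alias}, and identify the field $\F$ of order $q=2^k>2C$ with $\F_2^k$.
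All dot products are over $\F_2$.
Let $m$ be large and put $M:=q^{2m+1}$.
Name the first $2n$ coordinates of $u\in\F^{m+1}$ as $g_1,\lambda_1,\ldots,g_n,\lambda_n$, and call them the \textbf{main} coordinates.

\emph{Step 1: Phases.}
Order each pair $vw$ once and for all, and let $c$ be its color.
List its edges as $i_lj_l$ and apply Lemma~\ref{lem.alias} to their masses.
Put
\[
\Phi_{vw}(u):=\prod_lf_l(g_c)^{\lambda_c(l)},
\]
where $\lambda_c(l)\in\{0,1\}$ is the $l$th bit of $\lambda_c$.
Define shifts $\tau_i\in\F^{m+1}$ as follows.
For each pair, the $\lambda_c$-coordinate of $\tau_{j_l}$ is the $l$th unit vector, and all coordinates not specified in this way are zero.
Put
\[
\Psi_i(u):=\prod_{vw\,:\,i\in Z_{vw}}\Phi_{vw}(u+\tau_i).
\]
We claim that for the $vw$-edge $ij=i_lj_l$,
\begin{equation}
\label{eq.phase}
\overline{\Psi_i(u)}\Psi_j(u)=f_l(g_c)^{\pm1}\,\omega(u+\tau_i+\tau_j),\qquad
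\omega:=\prod_{v'w'\neq vw}\Phi_{v'w'}^{\,1_{Z_{v'w'}}(j)-1_{Z_{v'w'}}(i)},
\end{equation}
where the sign depends on $\lambda_c$ but not on $g_c$.
Indeed, the pair $vw$ contributes $f_l(g_c)^{\pm1}$.
Consider another pair $v'w'$, of color $c'$.
If $Z_{v'w'}$ contains both $i$ and $j$, then by (S3a) neither is shifted in $\lambda_{c'}$, and the two factors cancel.
If it contains just one of them, then the other lies in no set of color $c'$, and so is not shifted in $\lambda_{c'}$.
This proves \eqref{eq.phase}.
The function $\omega$ involves only main coordinates other than $g_c$ and $\lambda_c$.
By (S3b), it depends only on the class of $ij$.

\emph{Step 2: Affine maps.}
Fix disjoint sets $I_1,\ldots,I_n\subseteq\{1,\ldots,m\}$ of size $2n-1$.
We construct affine maps $\alpha_i\colon\F^{m+1}\to\F^m$ such that, for every edge $ij$ of color $c$, the map $\alpha_i+\alpha_j$
\begin{itemize}
\item[(i)] does not depend on $g_c$,
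\item[(ii)] lists in its rows $I_c$ the main coordinates of $u+\tau_i+\tau_j$ other than $g_c$, and
\item[(iii)] is a bijective function of the $m$ coordinates other than $g_c$.
\end{itemize}
In the rows $I_c$, take the constant term of $\alpha_i$ to be the relevant coordinates of $\tau_i$.
For the linear parts $\mathbf A_i$, conditions (i) and (ii) prescribe $\mathbf A_i+\mathbf A_j$ in the rows $I_c$ and the column $g_c$.
Each matrix position is thus constrained along edges of at most two colors.
Two induced matchings form a forest, so the constraints can be solved, with one free parameter for each tree and position.

Given (i) and (ii), condition (iii) asks that the square submatrix of $\mathbf A_i+\mathbf A_j$ outside the rows $I_c$ and the main columns be invertible.
Each position of this submatrix is constrained by at most one color, and that color is not $c$.
So $i$ and $j$ lie in different trees, and each tree has at most two slots.
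The determinant is therefore a nonzero polynomial of degree at most one in each parameter, and each parameter occurs in at most $2C$ such determinants.
Since $q>2C$, we can fix the parameters one at a time without making any determinant vanish identically.

\emph{Step 3: Fourier transforms.}
On $\Gamma:=\F^{m+1}\times\F^m$, define $F_i(u,y):=(-1)^{y\cdot\alpha_i(u)}\Psi_i(u)$.
Consider the Fourier transform of $\overline{F_i}F_j$ at $(s,t)$, for the edge $ij=i_lj_l$.
Averaging over $y$ imposes $(\alpha_i+\alpha_j)(u)=t$, which fixes every coordinate of $u$ but $g_c$.
Then averaging over $g_c$ gives $\hat f_l(s_c)$ or its conjugate, where $s_c$ is the coordinate of $s$ dual to $g_c$.
By \eqref{eq.phase} and (ii),
\begin{equation}
\label{eq.transform}
R_{ij}\,\widehat{\overline{F_i}F_j}(s,t)=q^{-m}\,\omega(t|_{I_c})\,\ii^{s_c(k)}\big(\pm x_l(s_c)\pm\ii y_l(s_c)\big).
\end{equation}
Apart from signs, this depends only on the $2nk$ bits of $(s_c,t|_{I_c})$.
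Call these the bits of color $c$, and call $s_c(k)$ the \textbf{distinguished} bit.
Different colors use disjoint sets of bits.

\emph{Step 4: Coordinates.}
For each ordered pair $(v,w)$, we choose $2nk$ linear functionals on $\Xi$, one for each bit of its color.
Attach them to the at most $C$ slots $i\in\cS_v$ that have a neighbor in $\cS_w$.
At each such $d_i$, the distinguished functional must take the value $e_i(d_i)$, and the others must vanish.
By hypothesis, each functional then ranges over a nonempty affine subspace of codimension at most $C$.
Choose them one at a time, each outside the span of the $e_i$ of these slots and the functionals already attached to these slots.
This span has dimension at most $C(1+2nkC)$, so the choice is possible when $m$ is large.

At slot $i$, add $e_i$ to each attached distinguished functional.
The attached functionals are now independent, vanish at $d_i$, and are indexed by distinct bits.
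They extend to a linear surjection $L_i\colon\Xi\to\Gamma$ with kernel $\{0,d_i\}$.
Define
\[
u_i(\xi):=M^{-1/2}\big(F_i(\gamma)(-1)^{\gamma\cdot L_i\xi}\big)_{\gamma\in\Gamma}.
\]
Then (a) holds, and $u_i(\xi)^*u_j(\xi')$ is the Fourier transform of $\overline{F_i}F_j$ at $L_i\xi+L_j\xi'$.
As $ij$ runs over the $vw$-edges, the bits of color $c$ of this frequency stay the same, except for the distinguished bit.
That bit becomes constant once $e_i(\xi)+e_j(\xi')$ is added to it.
By \eqref{eq.transform} and Lemma~\ref{lem.alias}, the sum in (b) is therefore a unimodular multiple of $q^{-m}(\pm x\pm\ii y)$ with $x^2+y^2=T_{vw}/q$.
Here we used the fact that $x$ and $y$ come from a common class, and so share the same $\omega$.
This proves (b).
\end{proof}

\section{Building a skeleton}

We will cut the projection of Lemma~\ref{lem.band} into segments and label the indices of each segment with groups.
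The following lemma gives exact control of the masses inside one segment.

\begin{lem}
\label{lem.segment}
Given $\eps$ and $b$, put $n=8b+1$.
There exist $\theta,w_0>0$ with the following property.
Let $\R$ be a real projection with diagonal in $[\eps,1-\eps]$ whose edges $ij$ satisfy $|i-j|\leq b$.
Let $I$ be an interval of $m_1+\cdots+m_n$ indices, each with diagonal entry $p$ except perhaps the first $n$.
Suppose the first $n$ and the last $n$ indices of $I$ are labeled by permutations of $1,\ldots,n$, and that label $x$ is to be used $m_x$ times in all.
These data determine the number $r_x$, defined as the sum of $R_{ii}(1-R_{ii})$ over the indices labeled $x$, less the mass of their edges that leave $I$.
Suppose $w_{xy}=w_{yx}$ satisfy
\[
\sum_{y\neq x}w_{xy}=r_x,\qquad|w_{xy}-\bar w|\leq\theta\bar w\quad\text{for some }\bar w\geq w_0.
\]
Then we can complete the labeling and conjugate $\R$ by an orthogonal matrix so that
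\begin{itemize}
\item[(a)] the edges in $I$ with labels $x$ and $y$ have total mass $w_{xy}$;
\item[(b)] each index of $I$ and its neighbors in $I$ have distinct labels;
\item[(c)] only off-diagonal entries with both indices in $I$, and outside its first and last $n$ indices, are changed, and each new edge has at least a quarter of the mass of some old edge.
\end{itemize}
\end{lem}

\begin{proof}
Implied constants depend on $\eps$ and $b$.
Put $m=\min m_x$.
The hypotheses give $m\asymp\bar w$ and $m_x-m=O(\theta m+1)$.
A \textbf{round} is a permutation of the labels.
We fill $I$ with $m$ rounds, so that equal labels are always more than $2b$ apart.
Between any two rounds, one can insert a buffer round that maintains this spacing.
Besides buffers and the two given rounds, we use the following.
\begin{itemize}
\item For each $x$, a round that begins with $x$ and has an extra $x$ inserted in the middle, repeated $m_x-m$ times.
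\item $J$ \textbf{runs}, each consisting of one uniformly random round repeated $J$ times, with different runs independent.
\item Repetitions of one more round, to fill the remaining space.
\end{itemize}
Take $J$ as large as possible, so that $J^2=m-O(\theta m+\sqrt m)$.

In every round of the $j$th run, rotate the coordinates in positions $2b+1$ and $6b+1$ through an angle whose squared sine is $\frac12+t_j$, where $|t_j|\leq\frac14$.
These two indices have equal diagonal entries, are not adjacent, and have disjoint neighborhoods.
All indices within distance $2b$ of them lie in the same round.
So (b) and (c) hold, and the vector of total masses has the form $w^0+\sum_jt_jg_j$.
Each $g_j$ lies in the space $\mathcal Z$ of edge weightings of $K_n$ with zero sum at every vertex, and $\|g_j\|_1=4Jp(1-p)$.

The space $\mathcal Z$ is an irreducible representation of $S_n$, namely the Specht module of shape $(n-2,2)$.
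Hence the expectation of $g_jg_j^*$ is a multiple of the identity on $\mathcal Z$, of order $J^2$.
Also, the masses inside each run are $O(J)$, and their expectation is a constant vector.
All other edges contribute $O(\theta m+J)$.
By Chebyshev's inequality, some outcome has the following two properties.
The operator $\mathbf G=\sum_jg_jg_j^*$ on $\mathcal Z$ satisfies $\|\mathbf G^{-1}\|=O(J^{-3})$, and $w^0$ is within $O(\theta J^2+J^{3/2})$ of a constant vector.
Now $w-w^0$ lies in $\mathcal Z$, which is orthogonal to the constants, so $\|w-w^0\|=O(\theta J^2+J^{3/2})$.
Then $t_j:=\langle g_j,\mathbf G^{-1}(w-w^0)\rangle=O(\theta+J^{-1/2})$ gives (a).
Finally, $|t_j|\leq\frac14$ if $\theta$ is small and $w_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.skeleton}]
Take $b$ and $\kappa$ from Lemma~\ref{lem.band}, and $n$, $\theta$ and $w_0$ from Lemma~\ref{lem.segment}.
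Implied constants depend only on $\eps$, and in Steps 1--4 they do not depend on the choices of $\beta$ and $T_0$ made there.

\emph{Step 1: Hosts and connectors.}
Let $G$ be the affine group of $\F_V$, and let $\mathcal B=\{0,\ldots,n-1\}\subseteq\F_V$.
Each $\gamma\in G$ gives a \textbf{host} with point set $\gamma\mathcal B$.
Let $\nu_0$ be multiplication by a primitive root, and for $0\neq x\in\mathcal B$, let $\nu_x$ be translation by $x$.
These maps generate $G$, and $\nu_x(0)=x$.
For each $x\in\mathcal B$, fix four disjoint sets of size $2b$ that avoid $x$, two in $\mathcal B$ and two in $\nu_x\mathcal B$.
The \textbf{connector} $(\gamma,x)$ leads from host $\gamma$ to host $\gamma\nu_x$.
Its $n$ points are its \textbf{center} $o=\gamma x$ and the images under $\gamma$ of the four sets.
We call these images $A,B$ (in the first host) and $A',B'$ (in the second).

The connectors are the arcs of a connected Cayley digraph on the hosts.
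Follow an Euler circuit, and create one \textbf{segment} for each visit to a host and one for each connector.
The segments alternate between the two kinds, and each host has $n$ of them.

A \textbf{seat} is a segment together with one of its points, and a \textbf{window} is a host together with one of its points.
A seat of a host segment belongs to the window of that host at the same point.
Likewise, the seats of a connector at $\{o\}\cup A\cup B$ belong to windows of its first host, and those at $\{o\}\cup A'\cup B'$ belong to windows of its second.
A central seat thus belongs to two windows.
Join two seats if they belong to a common window and at least one of them is in a host segment.
The resulting graph on the seats at a point $v$ has bounded degree.
It is connected, because the connectors $(\gamma,0)$ link all windows of the form $(\gamma,\gamma0)$ at $v$, and the other connectors link every remaining window at $v$ to one of these.

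\emph{Step 2: Classes.}
Each pair of points of a host gives a \textbf{host class}, to which we assign that pair in each of the host's segments.
In a connector, we assign a pair inside $\{o\}\cup A$ or inside $B$ to the corresponding class of the first host.
We assign a pair inside $\{o\}\cup A'$ or inside $B'$ to the corresponding class of the second host.
Each other pair of a connector forms a \textbf{private class}.

Give each private class over $\{v,w\}$ the quota $\beta T_{vw}$, where $\beta$ is a small dyadic rational.
Give the class of $\{v,w\}=\gamma\{x,y\}$ in host $\gamma$ the quota $\alpha_{xy}T_{vw}$.
Since $G$ is sharply $2$-transitive, there are dyadic rationals $\alpha_{xy}=\frac1{n(n-1)}+O(\beta)$, independent of $V$, for which the quotas over every $\{v,w\}$ sum to $T_{vw}$.

Next give each pair in each segment a weight.
A pair $\{v,w\}$ in a connector gets $\beta T_{vw}$, and the rest of each host quota is shared equally among the host's segments.
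If $\beta$ and $\eta$ are small, then the weights in each segment are within a factor $1\pm\theta/2$ of a constant $\bar w\geq\beta T$.
We take $T_0$ large in terms of $\beta$, $\theta$ and $w_0$.

The \textbf{load} of a seat is the total weight at its point in its segment.
Load can be transferred between adjacent seats without changing any class total.
Indeed, suppose the two seats belong to the window $(\gamma,v)$.
One of their segments is a segment of host $\gamma$, and the other contains a triangle $vyz$ whose pairs are assigned to classes of $\gamma$.
Add $(t/2,t/2,-t/2)$ to the weights of $(vy,vz,yz)$ in one segment, and subtract it in the other.
This transfers $t$ and changes no other load.

\emph{Step 3: Seating the slots.}
Fix $v$.
There are $n(V-1)$ hosts through $v$, and each shares a second point with $O(1)$ of the others.
We may therefore put the exceptional slots of $\cS_v$ in seats at $v$ of hosts that pairwise meet only in $v$.
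List all seats at $v$ in depth-first order along a spanning tree.
By \eqref{eq.balance}, their loads sum to $\sum_{i\in\cS_v}p_i(1-p_i)$.
By rounding partial sums, we can distribute the other slots of $\cS_v$ so that, on each initial part of the list, the total of $p_i(1-p_i)$ is within $1$ of the total load.
The discrepancy on any subtree is then at most $2$.
So transfers of size at most $2$ along the tree make the load of each seat equal to the sum of $p_i(1-p_i)$ over its slots.
Doing this for all $v$ changes each weight by $O(1)$.

\emph{Step 4: The projection.}
Lay out the segments consecutively, giving each one as many indices as it has slots.
Labels are now points of $\F_V$, and the indices of a segment labeled $v$ will be the slots of its seat at $v$.
Fix the first and last round of each segment.
A connector begins with the labels in $B$ and ends with those in $B'$.
The first and last $2b$ labels of a host segment avoid the $2b$ nearest labels of the neighboring connectors.
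Put exceptional slots in first rounds.
This determines the sequence of diagonal entries, and we apply Lemma~\ref{lem.band} to it.

An edge between two segments joins a host segment to the part $B$ or $B'$ of a connector.
Its two labels are distinct points of that host, and we assign it to their host class.
Suppose it has mass $t$, with label $v$ in the connector and label $w$ in the host segment.
Subtract $t$ from the weight of $vw$ in the host segment, and transfer load $t$ from the connector's seat at $v$ to the host segment's seat at $v$.
These adjustments again change each weight by $O(1)$.
Afterwards, the loads are the numbers $r_x$ of Lemma~\ref{lem.segment}, and each weight is within a factor $1\pm\theta$ of its $\bar w$.
Apply that lemma to every segment, and assign each edge inside a segment to the class of its pair of labels.
Every class now has total mass equal to its quota.

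\emph{Step 5: Verification.}
Each segment has $O(T_0)$ slots, and each pair of points lies in $O(1)$ segments.
Hence (S1) and (S2) hold for some $C$ that depends only on $\eps$.
The neighbors of an exceptional slot have labels in its own host, which gives the last assertion of the proposition.

For (S3), fix $\{v,w\}$.
For every segment that contains both points, mark all windows to which its seats at $v$ and $w$ belong.
Let $Z$ consist of the slots of all seats that belong to a marked window, together with some additional slots.
Namely, if exactly one of the two windows of a connector's central seat is marked, include the connector's slots in the part $A$ or $A'$ on the unmarked side.
Call this a \textbf{far part}.
Such a connector has its center in $\{v,w\}$, and it does not contain the other point of $\{v,w\}$, since otherwise both windows would be marked.
The bound on $|Z|$ and condition (S3c) hold after enlarging $C$.

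Both ends of a $vw$-edge lie in seats that belong to marked windows.
By (S1), any further neighbor in $Z$ would be in a far part.
But a slot of $\cS_v\cup\cS_w$ adjacent to a far part is a central slot of that connector.
All neighbors of such a slot lie in the connector, so it is on no $vw$-edge.
This proves (S3a).

Since $Z$ is a union of seats, (S3b) holds for private classes.
Consider an edge in the class of $\{y,z\}$ in host $\gamma$.
An end labeled $y$ lies in $Z$ precisely when the window $(\gamma,y)$ is marked, and likewise for $z$, with one exception.
The exception is an edge inside the union of a far part and its center.
In that case both ends are in $Z$, and neither window is marked.
So in all cases, $1_Z(i)-1_Z(j)$ is the difference of the indicators that $(\gamma,y)$ and $(\gamma,z)$ are marked.
This proves (S3b).
\end{proof}

\section{Tremain ETFs with larger blocks}

We turn to the parameters \eqref{eq.negative}, and put $V=(K-1)S-1$.
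A \textbf{$(K,S)$-covering} consists of $V$ points, a partition of the points into \textbf{cells} of size $2$ or $3$, and a list of $K$-element \textbf{blocks} (repeats allowed), such that
\begin{itemize}
\item[(i)] two points in different cells lie in exactly one block;
\item[(ii)] a cell of size $2$ lies in exactly three blocks;
\item[(iii)] a cell of size $3$ lies in exactly two blocks, and no other block contains two of its points.
\end{itemize}
For example, a Steiner triple system with a parallel class becomes a covering with $K=3$ when that class is listed twice.
In general, each point lies in $(V+1)/(K-1)=S$ blocks, so there are $D=VS/K$ blocks.

For each cell, designate two blocks that contain it, and write $b_v,b_v'$ for those of the cell of $v$.
Choose $\zeta_v$ to run through the square roots of unity on each cell of size $2$, and through the cube roots of unity on each cell of size $3$.
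Following~\cite{FJMP}, let $\mathbf E_v\colon\C^{S-2}\to\C^D$ send the standard basis to the basis vectors $\delta_b$ of the other $S-2$ blocks through $v$.

\begin{thm}
\label{thm.covering}
Given a $(K,S)$-covering with $K,S\geq3$ and a complex Hadamard matrix with columns $\{a_s\oplus\varphi_s\}_{s=1}^{S-1}$ in $\C\oplus\C^{S-2}$, the vectors
\[
\tau_{v,s}:=\mathbf E_v\varphi_s+a_s(\delta_{b_v}+\zeta_v\delta_{b_v'})
\]
form an equiangular tight frame with parameters \eqref{eq.negative}.
\end{thm}

\begin{proof}
For these parameters, the bound \eqref{eq.welch} equals $1/S$.
Each vector has $S$ unimodular entries, so it suffices to show that distinct vectors have unimodular inner product.
For $s\neq s'$, we have $\langle\tau_{v,s},\tau_{v,s'}\rangle=\langle\varphi_s,\varphi_{s'}\rangle+2a_s\overline{a_{s'}}=a_s\overline{a_{s'}}$.
If $v$ and $v'$ lie in different cells, then the two supports meet in one coordinate.
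If they are distinct points of one cell, then the designated blocks contribute $a_s\overline{a_{s'}}(1+\zeta_v\overline{\zeta_{v'}})$.
For a cell of size $3$, this is unimodular and is the whole inner product.
For a cell of size $2$, it vanishes, and the third block contributes a unimodular term.
\end{proof}

\begin{cor}
\label{cor.negative}
For every $K\geq3$ and all sufficiently large $S$ such that $K$ divides $S(S+1)$, there is an equiangular tight frame with parameters \eqref{eq.negative}.
It can be taken real if $K$ is even and there is a real Hadamard matrix of order $S-1$.
\end{cor}

\begin{proof}
Use cells of size $2$, with one cell of size $3$ if $V$ is odd.
Extend each cell to two blocks, one point at a time.
Never add a point that has already been added $2K$ times, or that shares a cell or an earlier block with a point of the current block.
This excludes at most $V/2+O_K(1)$ points, so the process succeeds.

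The pair multiplicities required by (i)--(iii) form a $(K-1)S$-regular multigraph.
Its number of edges is divisible by $\binom K2$, since $K$ divides $VS$.
Removing the chosen blocks leaves a simple graph of minimum degree $V-O_K(1)$, whose degrees are divisible by $K-1$ and whose number of edges is divisible by $\binom K2$.
By~\cite{BKLO}, there is $c_K>0$ such that every large graph on $V$ vertices with these divisibility properties and minimum degree at least $(1-c_K)V$ decomposes into $K$-cliques.
These cliques complete the covering.
Under the additional hypotheses, $V$ is even, so every $\zeta_v$ is real.
\end{proof}

\section{Consequences}

Theorem~\ref{thm.main} settles which redundancies $N/D$ occur.

\begin{cor}
For every rational $r>1$, there is an integer $D_0$ such that an equiangular tight frame of $rD$ vectors in $\C^D$ exists whenever $D_0$ divides $D$.
\end{cor}

Fallon and Iverson~\cite{FI} conjectured that $D\times2D$ ETFs exist for all $D$.
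The case $r=2$ confirms this for all multiples of a fixed power of two.

\begin{cor}
There are infinitely many equiangular tight frames for which none of $D$, $N-D$ and $N-1$ divides the product of the other two.
\end{cor}

\begin{proof}
In Theorem~\ref{thm.main}, take $N$ divisible by $30N_0$ and $D=2N/5$.
The three quotients are $\frac32(N-1)$, $\frac23(N-1)$ and $6(N/5)^2/(N-1)$, and none of them is an integer.
\end{proof}

A real ETF with $N>D+1>2$ yields a strongly regular graph with $v=N-1$, $k=\frac N2-1+\frac S2(\frac ND-2)$, $\lambda=\frac12(3k-v-1)$ and $\mu=\frac k2$, where $1/S$ is the bound \eqref{eq.welch}~\cite{Waldron}.
Corollary~\ref{cor.negative} therefore gives the following.

\begin{cor}
Let $K\geq6$ with $K\equiv2\bmod4$.
If $h$ is a sufficiently large order of a real Hadamard matrix and $K$ divides $(h+1)(h+2)$, then there is a strongly regular graph with
\[
v=(h+1)\big((K-1)h-1\big),\quad k=\tfrac12(h+2)\big((K-1)h-2\big),\quad\lambda=\tfrac12(3k-v-1),\quad\mu=\tfrac k2.
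\]
\end{cor}

For each such $K$, Dirichlet's theorem provides infinitely many Paley orders $h\equiv-1\bmod K/2$.
The real families in~\cite{FJ} have $K=5,6,10,15$.

The constant $N_0$ in Theorem~\ref{thm.main} is enormous, and our proof does not compute it.
It remains open whether the theorem holds for all large $N$, with no divisibility condition.

\end{document}
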